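\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\uR}{\underline{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{Left-symmetric algebroids and the stable existence\\ of affine structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the existence problem for flat affine structures on closed manifolds up to direct factors. A closed manifold $M$ is a factor of a closed affine manifold if and only if its tangent bundle is stably flat, and the other factor can be taken to be the product of a sphere and a torus. If $M$ is stably parallelizable of dimension $n$, then the Lie algebroid $TM\oplus\uR^{n+2}$ has a compatible left-symmetric structure, so that $M\times\T^{n+2}$ is affine. For every finitely presented group $\Pi$, the group $\Pi\times\Z^5$ is the fundamental group of a closed affine $9$-manifold. Finally, we determine the factors of compact complex affine manifolds. In particular, every closed stably parallelizable manifold admits a complex structure after multiplication by a solvmanifold.
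\end{abstract}

\section{Introduction}

An affine structure on a manifold is a flat torsion-free connection on its tangent bundle. Left-invariant affine structures on a Lie group correspond to left-symmetric products on its Lie algebra, and much of the theory of left-symmetric algebras grew out of the problem of deciding which closed manifolds are affine and what their fundamental groups are. See \cite{Burde,Milnor}.

Left-symmetric algebroids \cite{LSBC} contain both affine manifolds and left-symmetric algebras as special cases. Liu, Sheng and Bai \cite{LSB} showed that they are the Dirac structures of pre-symplectic algebroids and that each of them gives rise to a para-complex pre-symplectic algebroid. They also classified the exact pre-symplectic algebroids over a given affine manifold. These constructions start from a left-symmetric algebroid or an affine manifold. They leave open the question of which closed manifolds carry such a structure.

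The tangent bundle of an affine manifold is flat. On open manifolds this condition is sufficient, by the theorem of Gromov and Phillips \cite{Gromov,Phillips}. On closed manifolds it is not. No closed manifold with finite fundamental group is affine, and Smillie \cite{Smillie2} excluded many infinite groups. He also found closed manifolds with flat tangent bundle and nonzero Euler characteristic \cite{Smillie1}, which according to Chern's conjecture are not affine. On the positive side, the classical closed examples are of special topological types. They include solvmanifolds, Hopf manifolds, products of projective manifolds with a circle \cite{Benzecri,ST}, and the manifolds with diagonal holonomy studied by Benoist \cite{Benoist}. Bosio and Meersseman \cite{BM} used intersections of quadrics to obtain compact complex affine manifolds with arbitrary torsion in homology.

In this paper, we show that the difference between flat and affine disappears once a direct factor is allowed. For a closed manifold $M$ we prove the equivalence
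$$
M\times P\ \mbox{is affine for some closed manifold}\ P
\quad\Longleftrightarrow\quad
TM\ \mbox{is stably flat},
$$
and we show that $P$ can be the product of a sphere and a torus (Theorem \ref{thm:factor}). If $M$ is stably parallelizable of dimension $n$, a torus is enough: $M\times\T^{n+2}$ has an affine structure invariant under the torus (Theorem \ref{thm:torus}). The same holds for every closed $3$-manifold. An invariant affine structure is the same thing as a compatible left-symmetric structure on the Lie algebroid $TM\oplus\uR^{n+2}$. For simply connected $M$, stable parallelizability is also necessary (Corollary \ref{cor:sc}).

Then we give three applications. First, $\Pi\times\Z^5$ is the fundamental group of a closed affine manifold for every finitely presented group $\Pi$, and every finite complex is a homotopy retract of a closed affine manifold (Theorem \ref{thm:groups}). Second, $M$ is a factor of a compact complex affine manifold if and only if $TM$ is stably a flat complex vector bundle (Theorem \ref{thm:complex}). Third, every closed stably parallelizable manifold carries a transitive para-complex pre-symplectic algebroid (Corollary \ref{cor:presymp}). To our knowledge these results are new.

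Our manifolds come from closed transversals to a linear action of an abelian group. This is the method of \cite{Benzecri,LV,BM}, and manifolds of this kind are closely related to those analysed in \cite{Benoist} and to the totally hyperbolic actions of Zung and Minh \cite{ZM}. Unwinding a hyperbolic flow so that the developing map is far from injective goes back at least to Sullivan and Thurston \cite{ST}. The complex case uses the lattices of Inoue and Oeljeklaus--Toma \cite{Inoue,OT}. The new ingredient is that a single flow is universal. A product of hyperbolic flows on circles lifts to the periodic vector field $\sum\sin(2\theta_i)\,\partial/\partial\theta_i$ on $\R^d$, and after rescaling, the boundary of every compact domain immersed in $\R^d$ can be made transverse to it.

In Section 2, we collect the facts that we need about algebroids and open manifolds. In Section 3, we construct the transversals. Section 4 contains the existence theorems, and Section 5 the applications.

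All manifolds and maps are smooth, and $M$ always denotes a closed connected manifold of dimension $n\geq1$. We write $\T^m=\R^m/\Z^m$, and $\uR^m$ for the trivial vector bundle of rank $m$.\section{Preliminaries}

\subsection*{$\bullet$ Flat bundles and affine manifolds}

A real or complex vector bundle is {\bf flat} if it has local frames whose transition matrices are locally constant. We call these frames parallel. The tangent bundle $TM$ is {\bf stably flat} if $TM\oplus\uR^a$ admits a flat structure for some $a\geq0$. The manifold $M$ is {\bf stably parallelizable} if $TM\oplus\uR^a$ is trivial for some $a$. In that case $TM\oplus\uR$ is already trivial, because its rank exceeds the dimension of $M$.

An {\bf affine manifold} is a manifold with a flat torsion-free connection or, equivalently, an atlas with locally affine transition maps. Such manifolds are called flat manifolds in \cite{LSB}. Completeness is not assumed. A {\bf complex affine manifold} has an atlas whose transition maps are locally complex affine. In particular it is a complex manifold.

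\subsection*{$\bullet$ Left-symmetric algebroids}

\begin{defi}
Let $(A,[\cdot,\cdot],a_A)$ be a Lie algebroid over $M$. A {\bf compatible left-symmetric structure} on $A$ is an $\R$-bilinear product on $\Gamma(A)$ such that
\begin{gather}
(fx)\cdot y=f(x\cdot y),\qquad x\cdot(fy)=f(x\cdot y)+a_A(x)(f)\,y,\label{eq:leibniz}\\
x\cdot y-y\cdot x=[x,y],\qquad x\cdot(y\cdot z)-y\cdot(x\cdot z)=[x,y]\cdot z\label{eq:lsa}
\end{gather}
for all $x,y,z\in\Gamma(A)$ and $f\in C^\infty(M)$. With such a product, $A$ is a {\bf left-symmetric algebroid}.
\end{defi}

We give $TM\oplus\uR^m$ the bracket $[(X,f),(Y,g)]=([X,Y],Xg-Yf)$ and take the projection to $TM$ as its anchor. Its sections are the $\T^m$-invariant vector fields on $M\times\T^m$.

\begin{lem}\label{lem:dictionary}
Compatible left-symmetric structures on $TM\oplus\uR^m$ correspond bijectively to $\T^m$-invariant affine structures on $M\times\T^m$.
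\end{lem}

\begin{proof}
An invariant connection restricts to a product $x\cdot y=\nabla_xy$ of invariant vector fields, and this product satisfies \eqref{eq:leibniz}. Since there are local frames of invariant vector fields, every product satisfying \eqref{eq:leibniz} comes from a unique invariant connection. The two identities \eqref{eq:lsa} say that its torsion and its curvature vanish.
\end{proof}

\subsection*{$\bullet$ Open manifolds}

A manifold without boundary is {\bf open} if it has no compact component.

\begin{thm}[Gromov \cite{Gromov}, Phillips \cite{Phillips}]\label{thm:GP}
Let $U$ be an open manifold and $\mathcal F$ a foliation of a manifold $L$. If there is a fibrewise surjective bundle map $TU\to TL/T\mathcal F$, then its base map is homotopic to a map $U\to L$ transverse to $\mathcal F$.
\end{thm}

\begin{defi}
A {\bf sign atlas} on a $d$-manifold is an atlas whose transition maps are locally of the form $(u_1,\dots,u_d)\mapsto(\pm u_1,\dots,\pm u_d)$. It is {\bf untwisted} if its charts are the restrictions of a single immersion into $\R^d$.
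\end{defi}

\begin{lem}\label{lem:atlas}
Let $U$ be an open $d$-manifold. If $TU$ is a direct sum of real line bundles, then $U$ has a sign atlas. If $U$ is parallelizable, it has an untwisted one.
\end{lem}

\begin{proof}
Let $TU\cong L=L_1\oplus\dots\oplus L_d$, and choose a metric on each line bundle $L_i$. Local unit sections define fibre coordinates on $L$, which are unique up to signs. Their level sets form a foliation of $L$ whose normal bundle along the zero section is $L$ itself. By Theorem \ref{thm:GP}, there is a map $U\to L$ transverse to this foliation. Its compositions with the fibre coordinates are local diffeomorphisms to $\R^d$, and they give a sign atlas. If all the $L_i$ are trivial, the fibre coordinates can be chosen globally.
\end{proof}

\section{Transversals to a periodic vector field}

In this section, we construct closed hypersurfaces of prescribed diffeomorphism type that are transverse to the vector field
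\begin{equation}\label{eq:X}
X_\eps=\frac{\eps}{\pi}\sum_{i=1}^d\sin\Big(\frac{2\pi u_i}{\eps}\Big)\partial_i
=\sum_{i=1}^d\sin(2\theta_i)\frac{\partial}{\partial\theta_i},
\qquad \partial_i=\frac{\partial}{\partial u_i},\quad \theta_i=\frac{\pi u_i}{\eps},
\end{equation}
where $\eps>0$. This vector field is invariant under sign changes of the coordinates, so it is defined on any manifold with a sign atlas. The first step replaces an arbitrary function by a nearby one that is nondecreasing along $X_\eps$.

Consider the cubical subdivision of $\R^d$ with vertex set $\eps\Z^d$. Each point $c\in\frac\eps2\Z^d$ is the centre of exactly one cell. The set of vertices of that cell is
$$
V(c)=\{z\in\eps\Z^d\mid \|z-c\|_\infty\leq\eps/2\}.
$$
Fix an even smooth function $\beta:\R\to[0,1]$ with compact support in $(-1,1)$ such that
$$
\beta'(\tau)\leq0,\qquad \beta(\tau)+\beta(1-\tau)=1,\qquad 0\leq\tau\leq1.
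$$
Then $\beta'$ vanishes near $0$ and near $1$, and the integer translates of $\beta$ have sum $1$. For a smooth function $\varphi$ on an open subset of $\R^d$, put
\begin{equation}\label{eq:S}
\Phi(c)=\max_{z\in V(c)}\varphi(z),\qquad
(\cS_\eps\varphi)(u)=\sum_{c}\Phi(c)\prod_{j=1}^d\beta\Big(\frac{2(u_j-c_j)}{\eps}\Big),
\end{equation}
where $c$ runs over the points of $\frac\eps2\Z^d$ with $\|c-u\|_\infty\leq\eps/2$. This involves only the values of $\varphi$ on the cube $Q(u)=\{z\mid\|z-u\|_\infty\leq\eps\}$. Thus $\cS_\eps\varphi$ is a smooth function on the open set of those $u$ for which $Q(u)$ lies in the domain of $\varphi$. The operation $\cS_\eps$ commutes with sign changes of the coordinates.

\begin{lem}\label{lem:local}
The function $\psi=\cS_\eps\varphi$ has the following properties.
\begin{itemize}
\item[\rm(i)] $\min_{Q(u)}\varphi\leq\psi(u)\leq\max_{Q(u)}\varphi$.
\item[\rm(ii)] $X_\eps\psi\geq0$, with equality only at the critical points of $\psi$.
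\item[\rm(iii)] If $\partial_i\varphi\geq0$ on $Q(u)$, then $\partial_i\psi(u)\geq0$. If $\partial_i\varphi\leq0$ on $Q(u)$, then $\partial_i\psi(u)\leq0$.
\end{itemize}
\end{lem}

\begin{proof}
Property (i) holds because $\psi(u)$ is a convex combination of values of $\varphi$ on $Q(u)$.

Fix $i$ and write $u_i=b+\tau\eps/2$ with $b\in\frac\eps2\Z$ and $0\leq\tau\leq1$. For a centre $c$ with $c_i=b$, let $c'$ be the centre obtained by increasing its $i$-th coordinate by $\eps/2$. Differentiating \eqref{eq:S} gives
\begin{equation}\label{eq:derivative}
\partial_i\psi(u)=-\frac2\eps\,\beta'(\tau)\sum_{c_i=b}\big(\Phi(c')-\Phi(c)\big)\prod_{j\neq i}\beta\Big(\frac{2(u_j-c_j)}{\eps}\Big).
\end{equation}
This is zero if $\tau=0$ or $\tau=1$. For $0<\tau<1$ there are two cases.
\begin{itemize}
\item If $b\in\eps\Z$, then $V(c)\subset V(c')$. Hence $\partial_i\psi(u)\geq0$. Here $\sin(2\pi u_i/\eps)>0$.
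\item If $b\notin\eps\Z$, then $V(c')\subset V(c)$. Hence $\partial_i\psi(u)\leq0$. Here $\sin(2\pi u_i/\eps)<0$.
\end{itemize}
So $\sin(2\pi u_i/\eps)\,\partial_i\psi(u)>0$ whenever $\partial_i\psi(u)\neq0$. Summing over $i$ proves (ii).

Suppose that $\partial_i\varphi\geq0$ on $Q(u)$. Only the second case needs attention. There $V(c)$ is the union of $V(c')$ and its translate by $-\eps$ in the $i$-th direction. The maximum of $\varphi$ on $V(c)$ is therefore attained on $V(c')$, so $\Phi(c)=\Phi(c')$ and \eqref{eq:derivative} vanishes. This proves the first half of (iii). The second half follows by changing the sign of $u_i$.
\end{proof}

Property (ii) will give transversality, and property (iii) will show that the level sets keep their diffeomorphism type. We need to allow an additional flat bundle.

\begin{defi}
An {\bf admissible triple} $(U,f,E)$ of dimension $d$ consists of
\begin{itemize}
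\item[\rm(i)] a $d$-manifold $U$ with a sign atlas;
\item[\rm(ii)] a proper function $f:U\to\R$ that is bounded below and has no critical value in $[-1,1]$;
\item[\rm(iii)] a flat vector bundle $E\to U$, possibly of rank zero, with a fibre metric that need not be parallel.
\end{itemize}
Let $q:E\to\R$ be the squared norm, and regard functions on $U$ as functions on $E$. The {\bf level manifold} of the triple is
$$
N=\{f+q=0\}\subset E.
$$
\end{defi}

The function $f+q$ is proper and has no critical value in $[-1,1]$, so $N$ is a closed manifold. Let $R$ be the fibrewise Euler vector field of $E$, so that $Rq=2q$. For a vector field $Y$ on $U$, let $\widetilde Y$ be its horizontal lift to $E$. The function $\widetilde Yq$ is fibrewise quadratic. Consequently, over any compact subset of $U$,
\begin{equation}\label{eq:kappa}
(\widetilde Y+\kappa R)\,q\geq q\qquad\mbox{for all sufficiently large constants }\kappa.
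\end{equation}

\begin{pro}\label{pro:transversal}
Let $(U,f,E)$ be an admissible triple with level manifold $N$. There are $\eps,\kappa>0$ and a closed hypersurface $S\subset E$ that is diffeomorphic to $N$ and transverse to
$$
Z=\widetilde X_\eps+\kappa R.
$$
\end{pro}

\begin{proof}
{\it Step 1: the approximating function.} The set $C=\{f\leq1\}$ is compact. Hence there is $r>0$ such that each $p\in C$ lies in a chart whose image contains the cube of radius $r$ around $u(p)$. Cubes are connected, so any two parametrizations of this kind around $p$ differ by a single sign change. For $\eps<r/2$, applying $\cS_\eps$ to $f$ in these charts therefore gives a well-defined smooth function $g$ on $\{f<1\}$.

Choose $\delta>0$ with $\max_i|\partial_if|>\delta$ on the compact set $\{|f|\leq1\}$. Let $\chi:\R\to\R$ be an odd smooth function with $\chi(t)=0$ for $|t|\leq\delta$ and $\chi(t)>0$ for $t>\delta$. Since $\chi$ is odd, the vector field
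$$
Y=\sum_{i=1}^d\chi(\partial_if)\,\partial_i
$$
is globally defined. It satisfies $Yf\geq0$ everywhere and $Yf>0$ on $\{|f|\leq1\}$.

By uniform continuity, we can fix $\eps$ so small that for all $p\in C$ the following hold: $f$ varies by less than $1/4$ on $Q(u(p))$, and $\partial_if$ has constant sign on $Q(u(p))$ whenever $|\partial_if(p)|>\delta$. Parts (i) and (iii) of Lemma \ref{lem:local} then give
\begin{equation}\label{eq:g}
|g-f|<1/4,\qquad Yg\geq0\qquad\mbox{on }\{f<1\}.
\end{equation}

{\it Step 2: the hypersurface.} By Sard's theorem, $g$ has a regular value $\lambda$ with $|\lambda|<1/4$. Put
$$
S=\{g+q=\lambda\}\subset E|_{\{f<1\}},\qquad \Sigma=\{|f+q|\leq1/2\}.
$$
The set $\Sigma$ is compact and lies over $\{f\leq1/2\}$. By \eqref{eq:g}, $S$ is a closed subset of $\Sigma$ contained in its interior. In particular $S$ is compact.

Choose $\kappa$ so that \eqref{eq:kappa} holds over $C$ for both $X_\eps$ and $Y$. By Lemma \ref{lem:local}(ii),
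$$
Z(g+q)\geq X_\eps g+q\geq0,
$$
and $X_\eps g+q$ vanishes only where $q=0$ and $dg=0$. At a point of $S$ with $q=0$ we have $g=\lambda$, hence $dg\neq0$. Thus $Z(g+q)>0$ on $S$. It follows that $S$ is a smooth hypersurface transverse to $Z$.

{\it Step 3: the diffeomorphism type.} Put $Y'=\widetilde Y+\kappa R$. On $\Sigma$ we have
$$
Y'(g+q)\geq Yg+q\geq0,\qquad Y'(f+q)\geq Yf+q>0.
$$
The last inequality is strict because $|f|\leq1/2$ at the points of $\Sigma$ where $q=0$. For small $\eta>0$, the vector field $Y''=Y'+\eta Z$ therefore satisfies
$$
Y''(f+q)>0\ \mbox{ on }\Sigma,\qquad Y''(g+q)\geq0\ \mbox{ on }\Sigma,\qquad Y''(g+q)>0\ \mbox{ on }S.
$$
Since $\Sigma$ is compact, every trajectory of $Y''$ in $\Sigma$ runs from $\{f+q=-1/2\}$ to $\{f+q=1/2\}$, and it crosses $N$ exactly once, transversally. By \eqref{eq:g}, we have $g+q<\lambda$ at its initial point and $g+q>\lambda$ at its final point. So it also crosses $S$ exactly once, transversally. Following the trajectories gives a diffeomorphism from $N$ to $S$.
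\end{proof}

\section{Existence of affine structures}

In this section, we identify $Z$ with the quotient of a linear vector field by a linear group action. This turns the transversals of Section 3 into affine manifolds.

\begin{pro}\label{pro:affine}
Let $(U,f,E)$ be an admissible triple of dimension $d$ with level manifold $N$. Then $N\times\T^{d+1}$ has a $\T^{d+1}$-invariant affine structure.
\end{pro}

\begin{proof}
Take $\eps$, $\kappa$ and $S$ from Proposition \ref{pro:transversal}, and let $k$ be the rank of $E$. The group $G=\R^d\times\R$ acts linearly on $\mathbb V=(\R^2)^d\oplus\R^k$ by
\begin{equation}\label{eq:action}
(s,t)\cdot\big((x_i,y_i)_{i=1}^d,\,w\big)=\big((e^{s_i-t}x_i,\ e^{s_i+t}y_i)_{i=1}^d,\ e^{\kappa t}w\big).
\end{equation}
A chart of the sign atlas and a parallel frame give local coordinates $(\theta,w)$ on $E$, with $\theta$ as in \eqref{eq:X}. On the corresponding open subset $O$ of $S$, define
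\begin{equation}\label{eq:dev}
\sigma=\big((\cos\theta_i,\sin\theta_i)_{i=1}^d,\,w\big):O\to\mathbb V,\qquad
D:O\times G\to\mathbb V,\quad D(p,\gamma)=\gamma\cdot\sigma(p).
\end{equation}

We claim that $D$ is a local diffeomorphism. Both $O\times G$ and $\mathbb V$ have dimension $2d+k$. By equivariance, it is enough to show that the differential is onto at the points $(p,0)$. Use polar coordinates $(r_i,\theta_i)$ in the factors $\R^2$. The vectors $\partial/\partial s_i$ are sent to the radial vectors $\partial/\partial r_i$. Modulo these, the tangent space of $\mathbb V$ at $\sigma(p)$ is identified with $T_pE$ by the coordinates $(\theta,w)$. Under this identification $T_pS$ is sent to itself, and $\partial/\partial t$ is sent to
$$
\sum_{i=1}^d2\sin\theta_i\cos\theta_i\,\frac{\partial}{\partial\theta_i}+\kappa R=Z(p).
$$
Since $Z$ is transverse to $S$, the claim follows.

A change of chart and of parallel frame changes the signs of some of the $y_i$ and multiplies $w$ by a locally constant matrix. These linear maps of $\mathbb V$ commute with \eqref{eq:action}. Hence the maps $D$ differ on overlaps by locally constant linear maps, and the pull-backs of the standard connection of $\mathbb V$ fit together to a flat torsion-free connection on $S\times G$. This connection is $G$-invariant, because $D$ is equivariant and $G$ acts linearly. It descends to $S\times G/\Z^{d+1}\cong N\times\T^{d+1}$.
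\end{proof}

\begin{thm}\label{thm:factor}
For a closed connected $n$-manifold $M$, the following are equivalent:
\begin{itemize}
\item[\rm(i)] $M\times P$ admits an affine structure for some nonempty closed manifold $P$;
\item[\rm(ii)] $TM$ is stably flat.
\end{itemize}
More precisely, if $TM\oplus\uR^a$ is flat, then $M\times S^{2n+a-1}\times\T^{2n+1}$ admits an affine structure.
\end{thm}

\begin{proof}
If $M\times P$ is affine, its tangent bundle is flat. Restricting it to a slice $M\times\{p\}$ shows that $TM\oplus\uR^{\dim P}$ is flat.

Conversely, let $E_0=TM\oplus\uR^a$ be flat. By Whitney's theorem, $M$ immerses in $\R^{2n}$. The normal bundle $\nu$ has rank $n$ and satisfies $TM\oplus\nu\cong\uR^{2n}$. Its total space $U$ is therefore an open parallelizable $2n$-manifold, and it has an untwisted sign atlas by Lemma \ref{lem:atlas}. Choose fibre metrics on $\nu$ and $E_0$, put $f(v)=|v|^2-2$, and let $E$ be the pull-back of $E_0$ to $U$. Then $(U,f,E)$ is an admissible triple. Its level manifold is the bundle of spheres of radius $\sqrt2$ in
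$$
\nu\oplus E_0=\nu\oplus TM\oplus\uR^a\cong\uR^{2n+a}.
$$
So $N\cong M\times S^{2n+a-1}$, and Proposition \ref{pro:affine} applies with $d=2n$.
\end{proof}

\begin{thm}\label{thm:torus}
Let $M$ be a closed connected $n$-manifold such that $TM\oplus\uR$ is a direct sum of real line bundles. This holds, in particular, if $M$ is stably parallelizable. Then for every $m\geq n+2$, the manifold $M\times\T^m$ has a $\T^m$-invariant affine structure, and $TM\oplus\uR^m$ has a compatible left-symmetric structure.
\end{thm}

\begin{proof}
By Lemma \ref{lem:atlas}, the open manifold $U=M\times\R$ has a sign atlas. Put $f(p,\tau)=\tau^2-2$ and let $E$ have rank zero. This is an admissible triple of dimension $n+1$ whose level manifold consists of two copies of $M$. Proposition \ref{pro:affine} gives an invariant affine structure on $M\times\T^{n+2}$. For larger $m$, take the product with a Euclidean torus. The last assertion follows from Lemma \ref{lem:dictionary}.
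\end{proof}

\begin{cor}\label{cor:sc}
Let $M$ be a closed simply connected $n$-manifold and let $m\geq n+2$. The following are equivalent:
\begin{itemize}
\item[\rm(i)] $M$ is stably parallelizable;
\item[\rm(ii)] $TM\oplus\uR^m$ has a compatible left-symmetric structure;
\item[\rm(iii)] $M\times\T^m$ admits an affine structure;
\item[\rm(iv)] $M$ is a direct factor of a closed affine manifold.
\end{itemize}
\end{cor}

\begin{proof}
Theorem \ref{thm:torus} and Lemma \ref{lem:dictionary} give (i)$\Rightarrow$(ii)$\Rightarrow$(iii), and (iii)$\Rightarrow$(iv) is clear. If (iv) holds, then $TM$ is stably flat. A flat bundle over a simply connected manifold is trivial, so (i) follows.
\end{proof}

\begin{ex}
Homotopy spheres are stably parallelizable \cite{KM}. Hence $\Sigma\times\T^{n+2}$ is affine for every exotic $n$-sphere $\Sigma$.
\end{ex}

\begin{ex}\label{ex:three}
The product $M\times\T^5$ is affine for every closed $3$-manifold $M$, orientable or not. Indeed, let $L=\wedge^3TM$. The bundle $TM\otimes L$ is orientable, and its second Stiefel--Whitney class is $w_2(M)+w_1(M)^2$, which vanishes by Wu's formula. A spin bundle of rank $3$ over a $3$-complex is trivial. Hence $TM\cong L\oplus L\oplus L$, and Theorem \ref{thm:torus} applies.
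\end{ex}

\begin{rmk}
In the proof of Theorem \ref{thm:torus}, the $n+1$ summands of $X_\eps$ commute with each other. They therefore project along $X_\eps$ to commuting vector fields on $S$ with sum zero. These generate an action of $\R^n$ on $M$ which is locally a product of flows of the types $\partial/\partial x$ and $x\,\partial/\partial x$. Thus every manifold in Theorem \ref{thm:torus}, and in particular every closed $3$-manifold, has a totally hyperbolic action in the sense of \cite{ZM}.
\end{rmk}

\begin{rmk}
The torus cannot be omitted in general, since no closed simply connected manifold of positive dimension is affine. We do not know its least possible dimension. All the affine manifolds constructed here have Euler characteristic zero, so they do not decide Chern's conjecture. Theorem \ref{thm:factor} does show that each of Smillie's manifolds in \cite{Smillie1} is a factor of a closed affine manifold. No obstruction that passes to direct factors can exclude them.
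\end{rmk}

\section{Applications}

In this section, we apply the construction to fundamental groups, to complex structures and to pre-symplectic algebroids.

\subsection{Fundamental groups and homotopy types}

\begin{lem}\label{lem:handles}
Let $W$ be a compact connected parallelizable $d$-manifold built from handles of index at most $j<d$, and let $k\geq1$. There is an admissible triple $(U,f,E)$ of dimension $d$, with an untwisted atlas and with $E$ the trivial flat bundle of rank $k$, whose level manifold has a $(d+k-j-1)$-connected map to $W$.
\end{lem}

\begin{proof}
Let $U$ be $W$ with an infinite collar attached. It has an untwisted sign atlas by Lemma \ref{lem:atlas}. The handle decomposition gives a proper Morse function $f$ on $U$, bounded below, whose critical points have index at most $j$ and lie in $\{f<-1\}$. Put $E=U\times\R^k$ with the Euclidean fibre metric. Then $f+q$ is a Morse function with the same critical points and indices. The compact $(d+k)$-manifold $B=\{f+q\leq0\}$ deformation retracts onto $\{f\leq0\}\simeq W$. Reading $f+q$ from the top shows that $B$ is obtained, up to homotopy, from $N=\partial B$ by attaching cells of dimension at least $d+k-j$.
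\end{proof}

\begin{thm}\label{thm:groups}
\begin{itemize}
\item[\rm(i)] For every finitely presented group $\Pi$ and every $\ell\geq9$, there is a closed affine $\ell$-manifold with fundamental group $\Pi\times\Z^5$.
\item[\rm(ii)] Every finite connected simplicial complex is a homotopy retract of a closed affine manifold.
\end{itemize}
\end{thm}

\begin{proof}
(i) Attach one orientable $1$-handle to the $4$-ball for each generator of $\Pi$, and trivialize the tangent bundle of the result. Attach $2$-handles along disjoint circles representing the relators. The obstruction to extending the trivialization over a $2$-handle lies in $\pi_1SO(4)$. Since $\pi_1SO(2)\to\pi_1SO(4)$ is onto, it vanishes for a suitable framing. We obtain a parallelizable $4$-manifold $W$ with $\pi_1W=\Pi$.

Apply Lemma \ref{lem:handles} with $d=4$, $j=2$ and $k=\ell-8$. The level manifold $N$ has dimension $\ell-5$ and a $2$-connected map to $W$. So it is connected and $\pi_1N=\Pi$. By Proposition \ref{pro:affine}, $N\times\T^5$ is affine.

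(ii) Embed the complex $K$, of dimension $j$, in $\R^{2j+1}$, and let $W$ be a smooth regular neighbourhood. Lemma \ref{lem:handles} with $k=1$ gives a $(j+1)$-connected map $N\to W\simeq K$. This map has a right homotopy inverse, since $\dim K=j$. Thus $K$ is a homotopy retract of the affine manifold $N\times\T^{2j+2}$.
\end{proof}

By the Novikov--Boone theorem, $\Pi$ can have unsolvable word problem. There are therefore closed affine $9$-manifolds whose fundamental groups have unsolvable word problem, and so are neither residually finite nor linear.

\subsection{Complex affine manifolds}

We first define the second factor, following \cite{Inoue,OT}. The polynomial $x^3-x-1$ has one real root $\alpha>1$. Let $\alpha'$ be one of its nonreal roots. The two roots embed the ring $\Z[\alpha]$ as a lattice $\Lambda\subset\R\oplus\C$. Since $\alpha$ is a unit, multiplication by $(\alpha,\alpha')$ is an automorphism of $\Lambda$.

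Let $b_1,\dots,b_{2d}$ be the linear forms $s_1-t,\ s_1+t,\dots,s_d-t,\ s_d+t$ on $G=\R^{d+1}$. They take integer values on $\Z^{d+1}$. The group $\Delta_d=\Z^{d+1}\ltimes\Lambda^{2d}$ acts on $G\times(\R\oplus\C)^{2d}$ as follows: $\Lambda^{2d}$ translates the second factor, and $\mu\in\Z^{d+1}$ acts by
\begin{equation}\label{eq:deck}
\big(\gamma,(v_j,\zeta_j)_j\big)\longmapsto
\big(\gamma+(\log\alpha)\mu,\ (\alpha^{b_j(\mu)}v_j,\ (\alpha')^{b_j(\mu)}\zeta_j)_j\big).
\end{equation}
This action is free and properly discontinuous. The quotient $P_d$ is a $\T^{6d}$-bundle over $\T^{d+1}$, and it is a closed solvmanifold that depends only on $d$.

\begin{pro}\label{pro:complex}
Let $(U,f,E)$ be an admissible triple of dimension $d$ with level manifold $N$. Suppose that the sign atlas is untwisted and that $E$ is a flat complex vector bundle. Then $N\times P_d$ admits a complex affine structure.
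\end{pro}

\begin{proof}
Form the local diffeomorphisms $D$ of \eqref{eq:dev} using complex parallel frames of $E$. Write $D=(\xi_1,\dots,\xi_{2d},\omega)$, where the $\xi_j$ are the real coordinates $x_1,y_1,\dots,x_d,y_d$, and $\omega$ takes values in the complex vector space $\C^{k/2}$. Define
$$
D^\C:O\times G\times(\R\oplus\C)^{2d}\to\C^{4d}\oplus\C^{k/2},\qquad
D^\C=\big((\xi_j+\sqrt{-1}\,v_j,\ \zeta_j)_{j=1}^{2d},\ \omega\big).
$$
Up to the order of the real coordinates, this is the product of $D$ with an identity map. So it is a local diffeomorphism.

The atlas is untwisted, so the $\xi_j$ are globally defined on $S\times G$. On overlaps only $\omega$ changes, and it does so by a locally constant complex linear map. An element of $\Lambda^{2d}$ changes $D^\C$ by a translation. By \eqref{eq:action}, the transformation \eqref{eq:deck} multiplies $\xi_j$ by $\alpha^{b_j(\mu)}$. Hence it multiplies $\xi_j+\sqrt{-1}\,v_j$ by $\alpha^{b_j(\mu)}$, the coordinate $\zeta_j$ by $(\alpha')^{b_j(\mu)}$, and $\omega$ by a positive number. All these changes are complex affine. The maps $D^\C$ therefore induce a complex affine atlas on $S\times P_d\cong N\times P_d$.
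\end{proof}

\begin{thm}\label{thm:complex}
Let $M$ be a closed connected $n$-manifold.
\begin{itemize}
\item[\rm(i)] $M$ is a smooth direct factor of a compact complex affine manifold if and only if $TM\oplus\uR^a$ underlies a flat complex vector bundle for some $a$. In that case $M\times S^{2n+a-1}\times P_{2n}$ is complex affine.
\item[\rm(ii)] If $M$ is stably parallelizable, then $M\times P_{n+1}$ is a complex affine manifold of complex dimension $4n+4$.
\end{itemize}
Moreover, for every finitely presented group $\Pi$, the group $\Pi\times\Delta_4$ is the fundamental group of a compact complex affine manifold.
\end{thm}

\begin{proof}
The tangent bundle of a complex affine manifold is a flat complex vector bundle. Restriction to a slice gives the necessity in (i). The remaining assertions follow by applying Proposition \ref{pro:complex} to triples that we have already constructed. For (i), use the triple in the proof of Theorem \ref{thm:factor}. For (ii), use the triple in the proof of Theorem \ref{thm:torus}; its atlas can be chosen untwisted because $M\times\R$ is parallelizable. For the last assertion, use the triple in the proof of Theorem \ref{thm:groups}(i), with $k=2$ and $\R^2=\C$.
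\end{proof}

\subsection{Pre-symplectic algebroids}

Let $A$ be a left-symmetric algebroid. By \cite[Sections 3 and 5]{LSB}, the pseudo-semidirect product $A\oplus A^*$ is a pre-symplectic algebroid with anchor $x+\xi\mapsto a_A(x)$, and $x+\xi\mapsto x-\xi$ is a para-complex structure on it. If $A$ is the tangent bundle of an affine manifold, this pre-symplectic algebroid is exact. Conversely, the base of an exact pre-symplectic algebroid is affine by definition \cite[Section 4]{LSB}.

\begin{cor}\label{cor:presymp}
Let $M$ be a closed connected $n$-manifold.
\begin{itemize}
\item[\rm(i)] If $M$ is stably parallelizable, or if $n=3$, then $M$ carries a transitive para-complex pre-symplectic algebroid of rank $4n+4$.
\item[\rm(ii)] $M$ is a direct factor of a closed manifold carrying an exact pre-symplectic algebroid if and only if $TM$ is stably flat.
\end{itemize}
\end{cor}

\begin{proof}
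For (i), take the pseudo-semidirect product associated with the left-symmetric algebroid $TM\oplus\uR^{n+2}$ given by Theorem \ref{thm:torus} and Example \ref{ex:three}. Part (ii) follows from Theorem \ref{thm:factor}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Benoist} Y. Benoist, Tores affines, in \emph{Crystallographic groups and their generalizations}, Contemp. Math. 262, Amer. Math. Soc., 2000, 1--37.

\bibitem{Benzecri} J.-P. Benz\'ecri, Sur les vari\'et\'es localement affines et localement projectives, \emph{Bull. Soc. Math. France} 88 (1960), 229--332.

\bibitem{BM} F. Bosio and L. Meersseman, Real quadrics in $\C^n$, complex manifolds and convex polytopes, \emph{Acta Math.} 197 (2006), 53--127.

\bibitem{Burde} D. Burde, Left-symmetric algebras, or pre-Lie algebras in geometry and physics, \emph{Cent. Eur. J. Math.} 4 (2006), 323--357.

\bibitem{Gromov} M. Gromov, Stable mappings of foliations into manifolds, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 33 (1969), 707--734.

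\bibitem{Inoue} M. Inoue, On surfaces of class VII$_0$, \emph{Invent. Math.} 24 (1974), 269--310.

\bibitem{KM} M. Kervaire and J. Milnor, Groups of homotopy spheres I, \emph{Ann. of Math.} 77 (1963), 504--537.

\bibitem{LSB} J. Liu, Y. Sheng and C. Bai, Pre-symplectic algebroids and their applications, arXiv:1604.00146.

\bibitem{LSBC} J. Liu, Y. Sheng, C. Bai and Z. Chen, Left-symmetric algebroids, \emph{Math. Nachr.} 289 (2016), 1893--1908.

\bibitem{LV} S. L\'opez de Medrano and A. Verjovsky, A new family of complex, compact, non-symplectic manifolds, \emph{Bol. Soc. Brasil. Mat.} 28 (1997), 253--269.

\bibitem{Milnor} J. Milnor, On fundamental groups of complete affinely flat manifolds, \emph{Adv. Math.} 25 (1977), 178--187.

\bibitem{OT} K. Oeljeklaus and M. Toma, Non-K\"ahler compact complex manifolds associated to number fields, \emph{Ann. Inst. Fourier} 55 (2005), 161--171.

\bibitem{Phillips} A. Phillips, Smooth maps transverse to a foliation, \emph{Bull. Amer. Math. Soc.} 76 (1970), 792--797.

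\bibitem{Smillie1} J. Smillie, Flat manifolds with non-zero Euler characteristics, \emph{Comment. Math. Helv.} 52 (1977), 453--455.

\bibitem{Smillie2} J. Smillie, An obstruction to the existence of affine structures, \emph{Invent. Math.} 64 (1981), 411--415.

\bibitem{ST} D. Sullivan and W. Thurston, Manifolds with canonical coordinate charts: some examples, \emph{Enseign. Math.} 29 (1983), 15--25.

\bibitem{ZM} N. T. Zung and N. V. Minh, Geometry of nondegenerate $\R^n$-actions on $n$-manifolds, \emph{J. Math. Soc. Japan} 66 (2014), 839--894.

\end{thebibliography}

\end{document}
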